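\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\lotimes}{\otimes^{\mathbf{L}}}
\newcommand{\bsy}{\boldsymbol{y}}
\newcommand{\wt}[1]{\langle #1\rangle}
\newcommand{\ov}{\overline}

\theoremstyle{plain}
\newtheorem{introThm}{Theorem}
\newtheorem{introCor}[introThm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
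\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{subsec}[theorem]{}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}

\numberwithin{equation}{section}

\begin{document}

\title[Homology of tensor powers]{Homology of Tensor Powers over Local Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a commutative noetherian local ring with residue field of characteristic $p>0$, and let $M$ be a finitely generated $R$-module. We prove that $M$ has finite projective dimension if the derived tensor product of $p$ copies of $M$ has bounded homology. Hence every local ring of residue characteristic $2$ is Tor-persistent and satisfies the commutative Tachikawa conjecture. These properties were known for special classes of rings, such as fiber products. The proof uses a generic complex over a simplicial ring. As a second application, we show that in characteristic $p$ a single Frobenius pushforward detects finite projective dimension and, for $F$-finite rings, generates the bounded derived category.
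\end{abstract}

\maketitle

\section*{Introduction}

Much of what is known about the vanishing of homology over a local ring $(R,\m,k)$ comes from rings whose infinite free resolutions can be described. For a fiber product $R=S\times_kT$, Moore \cite{Moo} constructed minimal resolutions and determined the structure of cohomology modules over $\Ext_R(k,k)$. Building on that work, Nasseh and Sather-Wagstaff \cite{NS} showed that nontrivial fiber products have the following properties.
\begin{itemize}
\item If $M$ is a finitely generated $R$-module and $\Tor^R_i(M,M)=0$ for $i\gg0$, then $\pd_RM$ is finite.
\item If $D$ is a dualizing complex and $\Ext^i_R(D,R)=0$ for $i\gg0$, then $R$ is Gorenstein.
\end{itemize}
A ring with the first property is called \emph{Tor-persistent}; whether all local rings have it is asked in \cite{Seg,AINS}. The second property is a strong form of the commutative Tachikawa conjecture, studied by Avramov, Buchweitz and \c{S}ega \cite{ABS}.

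We prove both properties for every local ring of residue characteristic $2$. They are consequences of a theorem that holds in every positive residue characteristic.

Let $e$ be the embedding dimension of $R$, let $K$ be the Koszul complex on a minimal generating set of $\m$, and let $\fM$ be the kernel of $K\to k$. The powers $\fM^s=\bigoplus_h\m^{s-h}K_h$ are acyclic for $s\gg0$, by a result of Serre; see \cite[4.1.6]{Avr}. We write $s$ for the least positive integer with $\HH(\fM^s)=0$.

\begin{introThm}\label{introPower}
Let $R$ be a local ring whose residue field $k$ has characteristic $p>0$. Let $M$ be a complex of $R$-modules with $\HH(M)$ bounded below and finitely generated in each degree. If $\Tor^R_n(M,k)\neq0$, then
\[
\HH_i(\underbrace{M\lotimes_R\cdots\lotimes_RM}_{p})\neq0\quad\text{for some $i$ with}\quad pn-s-e<i\le pn.
\]
\end{introThm}

The ring need not be graded or Cohen--Macaulay, and it need not contain a field.

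\begin{introCor}\label{introTwo}
Let $R$ be a local ring of residue characteristic $2$.
\begin{enumerate}
\item If $M$ is a finitely generated $R$-module and $\Tor_i^R(M,M)=0$ for $s+e+1$ consecutive positive integers $i$, then $\pd_RM$ is finite.
\item If $D$ is a dualizing complex for $R$ and $\Ext_R^i(D,R)=0$ for $i\gg0$, then $R$ is Gorenstein.
\end{enumerate}
\end{introCor}

The earlier results known to us restrict the structure of $R$. Tor-persistence is proved in \cite{AINS} for several classes that include Golod rings and rings of small codepth, and in \cite{LMS} when $\m^3=0$; see also \cite{HSV}. For Cohen--Macaulay rings, with the hypothesis that $\Ext^i_R(\omega,R)$ vanishes for the canonical module $\omega$ and all $i>0$, the Tachikawa conjecture is known in the generically Gorenstein case \cite{ABS,HH} and in graded cases \cite{Zen,LMS}. Vanishing for $i=1$ is not enough, by an example of B\"ohmler and Marczinzik \cite{BM}. The conjecture is the case $M=\omega$ of the Auslander--Reiten conjecture, to which a noncommutative counterexample in characteristic $2$ is given in \cite{OAI}. Our method does not yield Corollary \ref{introTwo} in other residue characteristics.

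In place of a description of resolutions over $R$, we construct in section \ref{secGeneric} a generic complex over a simplicial ring, and prove that the Koszul homology of that ring vanishes in certain multidegrees. In section \ref{secPowers} this vanishing produces a cycle in the homotopy orbits of the $p$th tensor power, and the cycle can be specialized to any minimal complex.

The same vanishing controls the Frobenius endomorphism $F$. We write $F_*$ for restriction of scalars along $F$.

\begin{introThm}\label{introFrob}
Let $R$ be a local ring of prime characteristic, and let $K$ be the Koszul complex on a finite generating set of $\m$. For every complex $M$ of $R$-modules there is an isomorphism
\[
F_*(K\otimes_RM)\simeq F_*\HH(K\otimes_RM)
\]
in the derived category of $R$. The right hand side is a direct sum of shifts of $k$.
\end{introThm}

For sufficiently high iterates of $F$, a theorem of this kind is due to Avramov, Hochster, Iyengar and Yao \cite{AHIY}.

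\begin{introCor}\label{introTest}
Let $R$ be a noetherian ring of prime characteristic, and let $M$ and $N$ be finitely generated $R$-modules with $M\ne0$.
\begin{enumerate}
\item If $R$ is local and $\Tor_i^R(N,F_*M)=0$ for $e+1$ consecutive positive integers $i$, then $\pd_RN$ is finite.
\item If $R$ is local and $\Ext^i_R(F_*M,N)=0$ for $i\gg0$, then $N$ has finite injective dimension.
\item If $F$ is a finite map and $M$ has full support, then $F_*M$ generates $\mathsf{D}^b(\operatorname{mod}R)$ as a thick subcategory.
\end{enumerate}
\end{introCor}

Herzog \cite{Her} tested for finite projective dimension using infinitely many iterates of $F$, and Koh and Lee \cite{KL} using one high iterate. Avramov and Miller \cite{AM} showed that $F$ itself suffices for complete intersections. Generation by $F^r_*M$ is proved in \cite{BILMP} when $p^r$ exceeds the codepth of $R$, and for $r=1$ when $R$ is locally a complete intersection.

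\section{Simplicial rings and twisted modules}\label{secPrelim}

A prime $p$ is fixed throughout. Rings and simplicial rings are commutative, and local rings are noetherian. DG rings are graded commutative and are zero in negative homological degrees.

\begin{subsec}\label{shuffle}
We use \cite{May} as a reference for simplicial methods. The normalization of a simplicial abelian group $X$ is the complex $\Nm X$ with $\Nm_mX=\bigcap_{i\geq1}\Ker d_i$ and differential $d_0$. It is identified with the quotient of the chain complex of $X$ by the degenerate chains. One sets $\pi_mX=\HH_m(\Nm X)$. The functor $\Nm$ is an equivalence, with inverse $\Gamma$, and it commutes with additive functors applied levelwise.

The shuffle map $\Nm X\otimes\Nm Y\to\Nm(X\otimes Y)$ is a natural homotopy equivalence, and it is associative and symmetric. If $\Nm X$ and $\Nm Y$ vanish above degrees $a$ and $b$, then $\Nm(X\otimes Y)$ vanishes above degree $a+b$.

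For a simplicial ring $U$ the shuffle map makes $\Nm U$ a DG ring, functorially in $U$. For a simplicial $U$-module $X$ it makes $\Nm X$ a DG module, and it gives a map
\[
\Nm X\otimes_{\Nm U}\cdots\otimes_{\Nm U}\Nm X\to\Nm(X\otimes_U\cdots\otimes_UX)
\]
that commutes with permutations of the factors.
\end{subsec}

\begin{subsec}\label{kill}
Let $z\in\Nm_{n-1}U$ be a cycle, with $n\geq1$. One can \emph{adjoin a variable $x$ of degree $n$ with $\partial x=z$}; see \cite[\S4]{Iye}. The result is a simplicial ring $U'\supseteq U$ with $x\in\Nm_nU'$, such that $U'_m$ is the polynomial ring over $U_m$ on the degeneracies of $x$. These are indexed by the monotone surjections $[m]\to[n]$, so there are none when $m<n$.

In the same way one can adjoin to a simplicial $U$-module $X$ a generator $x$ of degree $n\geq0$ whose boundary is a given cycle. The new module $X'$ is levelwise the direct sum of $X$ and the free module on the degeneracies of $x$, and $X'/X\cong\Gamma(\Sigma^n\bbZ)\otimes U$.
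\end{subsec}

The next lemma is a special case of the connectivity theorem of Dold and Puppe \cite{DP}.

\begin{lemma}\label{symLemma}
Let $Q$ be a simplicial vector space with $Q_m=0$ for $m<n$, where $n\geq1$. For $r\geq2$ one has $\pi_m\Sym^rQ=0$ for all $m\le n$.
\end{lemma}
\begin{proof}
Only $m=n$ needs an argument. The space $\Sym^rQ_n$ is spanned by products $xy$ with $x\in Q_n$ and $y\in\Sym^{r-1}Q_n$, and all faces of $x$ and $y$ are zero. The simplicial identities show that $c=s_0(x)s_1(y)$ has $d_1c=xy$ and $d_ic=0$ for $i\neq1$. Thus $xy$ is a boundary.
\end{proof}

\begin{subsec}\label{orbits}
Let $G$ be the cyclic group of order $p$, with generator $\sigma$. It acts on $p$th tensor powers by permuting the factors, with the usual signs. Let $W$ be the standard resolution of $\bbZ$ over $\bbZ G$. Thus $W_t$ is free on one element $u_t$ for each $t\geq0$, and for $t\geq1$ one has
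\[
\partial u_t=\begin{cases}(\sigma-1)u_{t-1}&\text{for $t$ odd}\\(1+\sigma+\cdots+\sigma^{p-1})u_{t-1}&\text{for $t$ even.}\end{cases}
\]
The functor $-\otimes_GW$ preserves quasi-isomorphisms. The complex $\Fp\otimes_GW$ has zero differential.
\end{subsec}

For a module $X$ over an $\Fp$-algebra $A$, we write $F^*X$ for its base change along $F\colon A\to A$. The following classical fact underlies the construction of the Steenrod operations. The relation between $F^*$ and simplicial tensor constructions is used for finite free complexes by VandeBogert and Walker \cite{VW}.

\begin{lemma}\label{tateLemma}
Let $X$ be a free module over an $\Fp$-algebra $A$. For each $t\geq1$ the assignment $x\otimes a\mapsto x^{\otimes p}a\otimes u_t$ defines an isomorphism
\[
F^*X\cong\HH_t(G,X^{\otimes p})
\]
that is natural in the pair $(A,X)$.
\end{lemma}
\begin{proof}
The element $x^{\otimes p}\otimes u_t$ is a cycle, and $(xa)^{\otimes p}=x^{\otimes p}a^p$. The difference $(x+y)^{\otimes p}-x^{\otimes p}-y^{\otimes p}$ lies in the image of $1+\cdots+\sigma^{p-1}=(\sigma-1)^{p-1}$, so its tensor product with $u_t$ is a boundary. Hence the map is well defined, and it is clearly natural. For a basis $\{x_i\}$ of $X$, the module $X^{\otimes p}$ is the direct sum of the trivial modules $x_i^{\otimes p}A$ and a free $AG$-module. This gives bijectivity.
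\end{proof}

\begin{definition}\label{twistDefn}
Fix non-negative integers $b_0,b_1,b_2,\dots$. A \emph{twisting matrix} over a DG ring $B$ is a family $\theta=(\theta_{ij})_{0\le i<j}$, where $\theta_{ij}$ is a $b_i\times b_j$ matrix with entries in $B_{j-i-1}$, such that
\begin{equation}\label{MC}
\partial\theta_{ij}=(-1)^{i+1}\sum_{i<l<j}\theta_{il}\theta_{lj}.
\end{equation}
Let $V$ be the graded free abelian group with $V_j$ of rank $b_j$, and write a basis of $V_j$ as a row $v_j$. We let $B^\theta$ denote the right DG module $V\otimes B$ with
\[
\partial v_j=\sum_{i<j}v_i\theta_{ij}.
\]
Equation \eqref{MC} says that $\partial^2=0$. For a map $\rho\colon B\to B'$ of DG rings one has $B^\theta\otimes_BB'=(B')^{\rho(\theta)}$.
\end{definition}

\section{A generic complex}\label{secGeneric}

The integers $b_j$ remain fixed, and $\Lambda$ denotes either $\bbZ$ or $\Fp$.

\begin{notation}
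A \emph{weight} is an element $w$ of the free commutative monoid on symbols $\epsilon_1,\epsilon_2,\dots$. Its \emph{total weight} $|w|$ is the sum of its coefficients. For $0\le i\le j$ set
\[
w_{ij}=\epsilon_{i+1}+\cdots+\epsilon_j.
\]
The objects below are graded by weights, and all faces, degeneracies and differentials preserve this grading. We write $X\wt w$ for the component of weight $w$.
\end{notation}

\begin{construction}\label{generic}
For $j\geq1$ let $\theta_{j-1,j}$ be a $b_{j-1}\times b_j$ matrix of indeterminates of weight $\epsilon_j$. Let $P$ be the polynomial ring over $\Lambda$ on all of them, viewed as a constant simplicial ring.

Proceeding by induction on $j-i\geq2$, use \ref{kill} to adjoin a $b_i\times b_j$ matrix $\theta_{ij}$ of variables of degree $j-i-1$ and weight $w_{ij}$, with boundary given by \eqref{MC}. This is possible because $\sum_l\theta_{il}\theta_{lj}$ has degree $j-i-2$ and weight $w_{ij}$, and
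\[
\partial\sum_{i<l<j}\theta_{il}\theta_{lj}=\sum_{i<l<l'<j}\big((-1)^{i+1}+(-1)^{l-i-1}(-1)^{l+1}\big)\theta_{il}\theta_{ll'}\theta_{l'j}=0.
\]
Let $U$ be the union of the simplicial rings so obtained. Then $\theta$ is a twisting matrix over $\Nm U$. One has $U_0=P$, and $\pi_0U$ is the quotient of $P$ by the entries of the matrices $\theta_{j-1,j}\theta_{j,j+1}$.

Let $L$ be the Koszul complex over $P$ on the indeterminates, together with $p$ if $\Lambda=\bbZ$. Each exterior generator is given the weight of its boundary. The augmentation $L\to\Fp$ is a quasi-isomorphism. Set
\[
A=U\otimes_P\Fp\quad\text{and}\quad C=\Nm U\otimes_PL.
\]
Each $U_m$ is free over $P$, so $\Nm U$ is a bounded below complex of projective $P$-modules. Therefore the map of DG rings $C\to\Nm A$ is a quasi-isomorphism. The images of $\theta$ in $C$ and in $\Nm A$ are also denoted $\theta$.
\end{construction}

\begin{theorem}\label{vanishing}
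For $0\le i\le j$ one has
\[
\HH_m(C)\wt{pw_{ij}}\cong\pi_m(A)\wt{pw_{ij}}=0\quad\text{for}\quad m<j-i.
\]
\end{theorem}

The theorem is suggested by the fact that the $m$th Koszul homology of a commutative Koszul algebra lies in internal degrees at most $2m$; see \cite{ACI}.

\begin{proof}
The ring $A_m$ is the polynomial ring over $\Fp$ on the degeneracies of the entries of the matrices $\theta_{ab}$ with $b-a\geq2$. These variables generate the part $J$ of positive weight, which is a simplicial ideal. The decomposition by weight gives
\[
J/J^2=\bigoplus_{b-a\geq2}Q_{ab},\quad\text{where}\quad Q_{ab}=(J/J^2)\wt{w_{ab}},
\]
and $Q_{ab}$ is zero in simplicial degrees less than $b-a-1$.

The $J$-adic filtration is finite in each weight, and its associated graded object is $\Sym(J/J^2)$. It therefore suffices to prove the vanishing for the simplicial vector spaces
\begin{equation}\label{pieces}
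\bigotimes_{b-a\geq2}\Sym^{r_{ab}}Q_{ab}\quad\text{with}\quad\sum r_{ab}w_{ab}=pw_{ij}.
\end{equation}
Comparison of coefficients, and of total weights, gives
\[
r_{ab}\le p\quad\text{and}\quad\sum r_{ab}(b-a)=p(j-i).
\]

We claim that $\pi_m\Sym^rQ_{ab}=0$ when $0\le r\le p$ and $m<r(b-a)/p$. This is trivial for $r=0$. For $r=1$ it holds because
\[
b-a-1\geq(b-a)/2\geq(b-a)/p.
\]
For $2\le r\le p$, Lemma \ref{symLemma} gives vanishing for $m<b-a$, and $b-a\geq r(b-a)/p$.

By \ref{shuffle} and the K\"unneth formula, the homotopy of \eqref{pieces} now vanishes in degrees less than $\sum r_{ab}(b-a)/p=j-i$.
\end{proof}

The next lemma explains in what sense $C^\theta$ is generic.

\begin{lemma}\label{specialize}
Let $S$ be a $\Lambda$-algebra and $\bsy$ a finite sequence in $S$ with $p\in(\bsy)$. Let $K$ be the Koszul complex on $\bsy$, and set $\fM=\Ker(K\to S/(\bsy))$. Let
\[
T\colon\quad\cdots\to S^{b_2}\xrightarrow{a_2}S^{b_1}\xrightarrow{a_1}S^{b_0}\to0
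\]
be a complex whose matrices have entries in $(\bsy)$. There is a map of DG rings $\rho\colon C\to K$ such that
\[
\rho(\theta_{j-1,j})=a_j,\qquad\rho(\Nm_{\geq1}U)=0\quad\text{and}\quad\rho(C\wt w)\subseteq\fM^{|w|}.
\]
In particular, $C^\theta\otimes_CK\cong T\otimes_SK$.
\end{lemma}
\begin{proof}
Define $P\to S$ by $\theta_{j-1,j}\mapsto a_j$. As $a_ja_{j+1}=0$, it induces a map $\Nm U\to\pi_0U\to S$. The boundary of each exterior generator of $L$ is sent to an element of $(\bsy)=\partial K_1$. A choice of preimages in $K_1$ extends $P\to S$ to a map $L\to K$. The two maps define $\rho$.

The map $\rho$ kills $\Nm_{\geq1}U\otimes_PL$. The remaining summand $L$ is generated as a ring by elements of total weight $0$ and $1$, and those of total weight $1$ are sent into $\fM$. This gives the inclusion.
\end{proof}

\section{Tensor powers}\label{secPowers}

In this section $\Lambda=\bbZ$, and the elements of $V_j$ are given the weight $w_{0j}$. Set $\ov V=V\otimes\Fp$.

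\begin{notation}\label{powers}
For a DG $C$-algebra $B$, let $\calT(B)$ be the $p$th tensor power of $C^\theta\otimes_CB$ over $B$, with its action of $G$. Its underlying graded module is $V^{\otimes p}\otimes B$. The degree in $V^{\otimes p}$ defines an increasing filtration of $\calT(B)$ whose quotients are sums of shifts of $B$. Hence $\calT(C)\to\calT(\Nm A)$ is a quasi-isomorphism.

The augmentation $C\to\Fp$ kills $\theta$, so $\calT(\Fp)=\ov V^{\otimes p}$, with zero differential. For a basis element $v$ of $V_n$, let
\[
\lambda_v\colon\calT(C)\to\ov V^{\otimes p}\to\Sigma^{pn}\Fp
\]
be the chain map that takes the coefficient of $v^{\otimes p}$. As $(-1)^{n(p-1)}=1$ in $\Fp$, the element $v^{\otimes p}$ of $\ov V^{\otimes p}$ and the map $\lambda_v$ are $G$-invariant.
\end{notation}

Theorem \ref{introPower} is deduced from the following result.

\begin{proposition}\label{cycle}
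For each basis element $v$ of $V_n$ there is a cycle $z$ in $\calT(C)\otimes_GW$, of degree $pn+1$ and weight $pw_{0n}$, with $(\lambda_v\otimes W)(z)=1\otimes u_1$.
\end{proposition}

To prove it we replace $(\Nm A)^\theta$ with a simplicial module, to which Lemma \ref{tateLemma} applies levelwise.

\begin{construction}\label{module}
Set $X^{-1}=0$. For $j\geq0$, let $X^j$ be the simplicial $A$-module obtained from $X^{j-1}$ by adjoining a row $v_j$ of generators of degree $j$ and weight $w_{0j}$, with $\partial v_j=\sum_{i<j}v_i\theta_{ij}$. The right hand side consists of cycles, by \eqref{MC}. The module $X=\bigcup_jX^j$ is levelwise free, the filtration is levelwise split, and
\begin{equation}\label{filtration}
X^j/X^{j-1}\cong\Gamma(\Sigma^j\ov V_j)\otimes A.
\end{equation}
Set $\ov X=X\otimes_A\Fp$. The entries of $\theta$ have positive weight, so $\ov X=\Gamma\ov V$.

There is an evident map $(\Nm A)^\theta\to\Nm X$. By \ref{shuffle} it induces a commutative square of complexes of $G$-modules
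\begin{equation}\label{square}
\begin{array}{ccc}
\calT(\Nm A)&\longrightarrow&\Nm(X^{\otimes p})\\
\downarrow&&\downarrow\\
\ov V^{\otimes p}&\longrightarrow&\Nm(\ov X^{\otimes p})
\end{array}
\end{equation}
where $X^{\otimes p}$ is formed over $A$. The horizontal maps are quasi-isomorphisms. Indeed, the lower one is a shuffle map. The upper one is compatible with the filtrations given by \ref{powers} and \eqref{filtration}, and on associated graded objects it is the shuffle map $\ov V^{\otimes p}\otimes\Nm A\to\Nm((\Gamma\ov V)^{\otimes p}\otimes A)$.
\end{construction}

We form $F^*X$ levelwise. If $x$ and $a$ have weights $w$ and $w'$, then $x\otimes a\in F^*X$ is given the weight $pw+w'$. The isomorphism in Lemma \ref{tateLemma} then preserves weights.

\begin{lemma}\label{frobLemma}
Set $w=pw_{0n}$. One has $\pi_m(F^*X)\wt w=0$ for $m<n$, and $\pi_m(F^*\ov X)\wt w=0$ for $m\neq n$. The map $\pi_n(F^*X)\wt w\to\pi_n(F^*\ov X)\wt w$ is surjective.
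\end{lemma}
\begin{proof}
One has $(F^*\ov X)\wt w\cong\Gamma(\Sigma^n\ov V_n)$. By \eqref{filtration}, the kernel of the surjection $(F^*X)\wt w\to(F^*\ov X)\wt w$ has a finite filtration with quotients
\[
\Gamma(\Sigma^j\ov V_j)\otimes A\wt{pw_{jn}}\quad\text{for}\quad0\le j<n.
\]
By Theorem \ref{vanishing}, these have no homotopy in degrees less than $j+(n-j)=n$. The assertions follow from the long exact homotopy sequence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cycle}]
Set $w=pw_{0n}$. The first quadrant double complex $\Nm_m(X^{\otimes p})\wt w\otimes_GW_t$, filtered by $m$, has a spectral sequence
\[
E^2_{m,t}=\pi_m\HH_t(G,X^{\otimes p})\wt w\Longrightarrow\HH_{m+t}\big(\Nm(X^{\otimes p})\otimes_GW\big)\wt w
\]
with differentials $E^r_{m,t}\to E^r_{m-r,t+r-1}$. It maps to the corresponding spectral sequence $\ov E$ for $\ov X$. For $t\geq1$, Lemma \ref{tateLemma} gives
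\[
E^2_{m,t}\cong\pi_m(F^*X)\wt w\quad\text{and}\quad\ov E^2_{m,t}\cong\pi_m(F^*\ov X)\wt w.
\]
Set $q=(p-1)n+1$. By Lemma \ref{frobLemma}, in both spectral sequences the differentials that leave the position $(n,q)$ have zero targets for $r\geq2$, and $E^2_{n,q}\to\ov E^2_{n,q}$ is surjective. Hence $E^\infty_{n,q}\to\ov E^\infty_{n,q}$ is surjective.

In total degree $pn+1$ the only term of $\ov E^2$ that can be nonzero is $\ov E^2_{n,q}$. For $t\geq1$ this follows from Lemma \ref{frobLemma}. For $t=0$, note that $\ov X^{\otimes p}\wt w=\Gamma(\Sigma^n\ov V_n)^{\otimes p}$, whose normalization vanishes above degree $pn$ by \ref{shuffle}. It follows that the map
\[
\HH_{pn+1}\big(\Nm(X^{\otimes p})\otimes_GW\big)\wt w\to\HH_{pn+1}\big(\Nm(\ov X^{\otimes p})\otimes_GW\big)\wt w
\]
is surjective. In view of \eqref{square} and \ref{powers}, so is the map
\[
\HH_{pn+1}\big(\calT(C)\otimes_GW\big)\wt w\to\HH_{pn+1}\big(\ov V^{\otimes p}\otimes_GW\big)\wt w.
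\]
Choose a cycle $z$ whose class maps to that of $v^{\otimes p}\otimes u_1$. Since $\Fp\otimes_GW$ has zero differential, one gets $(\lambda_v\otimes W)(z)=1\otimes u_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{introPower}]
Let $T$ be a minimal free resolution of $M$. After a shift we may assume $T_j=0$ for $j<0$. Let $b_j$ be the rank of $T_j$. By hypothesis $b_n\neq0$, so we may choose $v$ and $z$ as in Proposition \ref{cycle}.

As $p\in\m$, Lemma \ref{specialize} gives a map $\rho\colon C\to K$. Set
\[
Z=\calT(K/\fM^s)\cong T^{\otimes p}\otimes_RK/\fM^s.
\]
The map $T^{\otimes p}\otimes_RK\to Z$ is a quasi-isomorphism, because $\fM^s$ is acyclic and $T^{\otimes p}$ is a bounded below complex of free modules.

Write $z=\sum_tz_t\otimes u_t$, with $z_t\in\calT(C)$ of degree $pn+1-t$. Consider the component of $z_t$ in $(V^{\otimes p})_d\otimes C$. It can be nonzero only if $d\le pn+1-t$. The elements of $(V^{\otimes p})_d$ have total weight $d$, and $z_t$ has total weight $pn$. So the coefficients of this component have total weight
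\[
pn-d\geq t-1,
\]
and $\rho$ sends them into $\fM^{t-1}$. Thus $z_t$ maps to zero in $Z$ for $t>s$, and the image of $z$ is a cycle in $Z\otimes_GW_{\le s}$. Set $W'=W_{\le s}/W_0$, and let $z'$ be the resulting cycle in $Z\otimes_GW'$.

The composite $C\to K/\fM^s\to k$ factors through the augmentation $C\to\Fp$. Taking the coefficient of $v^{\otimes p}$ modulo $\fM$ therefore defines a $G$-invariant chain map $Z\to\Sigma^{pn}k$ that is compatible with $\lambda_v$. It sends $z'$ to the nonzero element $1\otimes u_1$ of $\Sigma^{pn}k\otimes_GW'$, a complex with zero differential. Hence $z'$ is not a boundary, and
\[
\HH_{pn+1}(Z\otimes_GW')\neq0.
\]

The complex $Z\otimes_GW'$ has a filtration with quotients $\Sigma^tZ$ for $1\le t\le s$. So $\HH_m(T^{\otimes p}\otimes_RK)\neq0$ for some $m$ with $pn-s<m\le pn$. Finally, $T^{\otimes p}\otimes_RK$ has a filtration whose quotients are sums of copies of $\Sigma^hT^{\otimes p}$ for $0\le h\le e$. Hence $\HH_{m-h}(T^{\otimes p})\neq0$ for some such $h$, and $i=m-h$ is in the required range.
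\end{proof}

Theorem \ref{introPower} shows that a complex $M$ as in its statement is perfect whenever its $p$th derived tensor power has bounded homology. For $p=2$ this has a dual form.

\begin{corollary}\label{dual}
Let $R$ be a local ring of residue characteristic $2$ with a dualizing complex $D$, and set $(-)^\dagger=\RHom_R(-,D)$. If $M$ is a complex with finitely generated homology and $\Ext^i_R(M,M^\dagger)=0$ for $i\gg0$, then $M$ is perfect.
\end{corollary}
\begin{proof}
The complex $\RHom_R(M,M^\dagger)\simeq(M\lotimes_RM)^\dagger$ has bounded homology. The functor $(-)^\dagger$ preserves boundedness, and $Y\simeq Y^{\dagger\dagger}$ holds for every complex $Y$ whose homology is finitely generated in each degree; see \cite[V.2.1]{Har}. Thus $M\lotimes_RM$ has bounded homology, and Theorem \ref{introPower} applies.
\end{proof}

For instance, over a Gorenstein local ring of residue characteristic $2$, a maximal Cohen--Macaulay module $M$ with $M\cong\Hom_R(M,R)$ and $\Ext^i_R(M,M)=0$ for $i\gg0$ is free.

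\begin{proof}[Proof of Corollary \ref{introTwo}]
(1) One of the last two of the given integers is even, say equal to $2n$. Then $\Tor_i^R(M,M)=0$ for $2n-s-e<i\le2n$. Theorem \ref{introPower} gives $\Tor_n^R(M,k)=0$, so $\pd_RM<n$.

(2) One has $D^\dagger\simeq R$, so $D$ is perfect by Corollary \ref{dual}. Hence $R\simeq\RHom_R(D,D)$ has finite injective dimension.
\end{proof}

\section{The Frobenius map}\label{secFrob}

In this section $\Lambda=\Fp$. The first result needs no noetherian hypothesis.

\begin{theorem}\label{split}
Let $S$ be an $\Fp$-algebra, and let $\bsy$, $K$ and $T$ be as in Lemma \ref{specialize}. There is an isomorphism of DG $K$-modules
\[
F^*T\otimes_SK\cong\bigoplus_{j\geq0}\Sigma^jK^{b_j}
\]
that is the identity on $F^*T_0\otimes_SK=K^{b_0}$.
\end{theorem}
\begin{proof}
The levelwise Frobenius is an endomorphism of the simplicial ring $U$. It induces an endomorphism of the DG ring $\Nm U$ that multiplies weights by $p$. Let $\eta$ be the image of $\theta$ under this endomorphism. It is a twisting matrix, and $\eta_{ij}$ has weight $pw_{ij}$. The map $\rho$ of Lemma \ref{specialize} sends $\eta_{j-1,j}$ to the matrix of $p$th powers of the entries of $a_j$, and it kills $\eta_{ij}$ for $j-i\geq2$. Therefore
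\[
C^\eta\otimes_CK\cong F^*T\otimes_SK.
\]

Give the generators $v_j$ of $C^\eta$ the weight $pw_{0j}$, so that the differential preserves weights. It suffices to find rows of cycles
\[
z_j\in v_j+\sum_{i<j}V_i\otimes C
\]
of degree $j$ and weight $pw_{0j}$, since these form a $C$-basis of $C^\eta$. Take $z_0=v_0$, and suppose that $z_0,\dots,z_{j-1}$ have been found. They form a basis of the submodule generated by $v_0,\dots,v_{j-1}$, so
\[
\partial v_j=\sum_{i<j}z_ic_i
\]
for matrices $c_i$ over $C$ of degree $j-i-1$ and weight $pw_{ij}$. The equality $\partial^2v_j=0$ shows that each $c_i$ consists of cycles. By Theorem \ref{vanishing} one has $c_i=\partial c_i'$, with $c_i'$ of the same weight. Now set $z_j=v_j-\sum_{i<j}(-1)^iz_ic_i'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{introFrob}]
Set $Z=F_*(K\otimes_RM)$, and let $T$ be a minimal free resolution of $k$, with $T_0=R$. Theorem \ref{split} gives isomorphisms of complexes of abelian groups
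\[
T\otimes_RZ\cong F^*T\otimes_RK\otimes_RM\cong\bigoplus_{j\geq0}\Sigma^j(K\otimes_RM)^{b_j},
\]
under which $T_0\otimes_RZ$ corresponds to the summand with $j=0$. So the natural map $Z\to k\lotimes_RZ$ is injective in homology.

Let $Y\to Z$ be a semifree resolution. Then $\HH(Y)\to\HH(k\otimes_RY)$ is an injection of graded $k$-vector spaces, so it has a left inverse. As $k\otimes_RY$ is a complex of vector spaces, this left inverse is induced by a chain map $k\otimes_RY\to\HH(Y)$. The composite $Y\to k\otimes_RY\to\HH(Y)$ is an $R$-linear quasi-isomorphism.
\end{proof}

In particular, for every $R$-module $M$ the cohomology module $\Ext_R(F_*(K\otimes_RM),k)$ is free over $\Ext_R(k,k)$.

\begin{proof}[Proof of Corollary \ref{introTest}]
Suppose first that $R$ is local. Let $K$ be the Koszul complex on $e$ generators of $\m$, and set $Z=F_*(K\otimes_RM)$. The complex $Z$ is concentrated in degrees $0,\dots,e$, and its terms are finite direct sums of copies of $F_*M$. Since $\HH_0(Z)\neq0$, Theorem \ref{introFrob} shows that $k$ is a direct summand of $Z$ in the derived category.

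(1) If $\Tor_i^R(N,F_*M)=0$ for $n-e\le i\le n$, then $\Tor_n^R(N,Z)=0$. Hence $\Tor_n^R(N,k)=0$.

(2) For $i\gg0$ one has $\Ext^i_R(Z,N)=0$, and hence $\Ext^i_R(k,N)=0$.

(3) Let $\calC$ be the thick subcategory generated by $F_*M$. By the existence of prime filtrations, it suffices to show that $R/\p$ is in $\calC$ for every prime ideal $\p$. If this fails, choose $\p$ maximal with $R/\p\notin\calC$. Then $\calC$ contains every object of $\mathsf{D}^b(\operatorname{mod}R)$ with support in $V(\p)\setminus\{\p\}$.

Let $K$ be the Koszul complex on generators of $\p$. The complex $Z=F_*(K\otimes_RM)$ lies in $\calC$ and has support $V(\p)$. By Theorem \ref{introFrob}, applied to $R_\p$, there is a nonzero finite direct sum $Z'$ of shifts of $R/\p$ with $Z'_\p\simeq Z_\p$. Morphisms in $\mathsf{D}^b(\operatorname{mod}R)$ commute with localization, so some morphism $Z'\to Z$ becomes an isomorphism at $\p$. Its cone has support in $V(\p)\setminus\{\p\}$, and so lies in $\calC$. Thus $Z'$ is in $\calC$, and so is $R/\p$. This is a contradiction.
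\end{proof}

\end{document}
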